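\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{coroll}[prop]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Cauchy--Binet formulae, Cayley identities,\\
and the Bernstein--Sato polynomials\\ of generalized minors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f_1,\dots,f_r$ be the generalized principal minors attached to
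arbitrary dominant weights of a complex semisimple group $G$, and let
$m\in\N^r$. We prove an identity
\[
\sum_a \psi_a(g^{-1})\,u_a(s)\,f^{s+m}=b_m(s)\,f^s .
\]
The left side is a Cauchy--Binet sum in which one family of minors is
replaced by elements $u_a(s)$ of the enveloping algebra. The polynomial
$b_m$ is an explicit product of linear forms, with exponents computed
from Weyl's dimension formula for a Levi subgroup. We show that $b_m$
generates the Bernstein--Sato ideal. This determines the $b$-function of
the complement of the big cell in every flag variety $G/P$, and proves
the irreducibility criterion for scalar generalized Verma modules
conjectured by Gyoja. Cayley's formula for the determinant and
Kashiwara's formula for $G/B$ are special cases. We also prove the
conjecture of Caracciolo, Sokal and Sportiello that a Cayley identity
with constant coefficients always gives the minimal polynomial.
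\end{abstract}

\section{Introduction}

\subsection{The Cayley identity}

For two $N\times N$ matrices $g,h$ and $[n]=\{1,\dots,n\}$, the
Cauchy--Binet formula reads
\begin{equation}\label{CB}
\det (gh)_{[n],[n]}=\sum_{|I|=n}\det g_{[n],I}\,\det h_{I,[n]} .
\end{equation}
Capelli's identity is its counterpart for a matrix of variables $X$ and
the matrix of derivatives $\partial$. Caracciolo and Sportiello
\cite{CS}, continuing their work with Sokal \cite{CSS1}, extended it to
more general commutation rules. Applied to a power of the $n\times n$
determinant, Capelli's identity gives the Cayley identity
\begin{equation}\label{cayley}
\det(\partial)\,(\det X)^{s+1}=(s+1)(s+2)\cdots(s+n)\,(\det X)^s .
\end{equation}
Many identities of this type are proved in \cite{CSS2}, where it is also
asked when the polynomial on the right is the smallest possible one.

To state that question, let $f=(f_1,\dots,f_r)$ be nonzero regular
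functions on a smooth affine variety with ring of differential operators
$\cD$. Put $s=(s_1,\dots,s_r)$ and $f^s=\prod_i f_i^{s_i}$. For
$m\in\N^r$ the \emph{Bernstein--Sato ideal} is
\[
\mathcal{B}_m(f)=\{\,b\in\C[s] : b(s)f^s\in\cD[s]\,f^{s+m}\,\}.
\]
For $r=m=1$ its monic generator is the \emph{Bernstein--Sato
polynomial}, or \emph{$b$-function}, of $f$. For $r>1$ the ideal need
not be principal.

The determinant is a local equation for the complement of the big cell
in a Grassmannian. Every flag variety $G/P$ has such a divisor, and one
may ask for its Cayley identity. Two extreme cases are understood. When
the unipotent radical of $P$ is abelian, one gets the Cayley--Capelli
identities of Jordan algebras \cite{KS}; their relation with generalized
Verma modules was worked out by Suga \cite{Suga} and Wachi \cite{Wachi}.
When $P$ is a Borel subgroup, the formula is due to Kashiwara
\cite{Kas}. Gyoja \cite{Gyo} studied general $P$. He conjectured that
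the $b$-function decides the irreducibility of the scalar generalized
Verma modules, and checked this in many cases. To our knowledge neither
a general formula for the $b$-function nor a proof of the conjecture was
available. We give both.

\subsection{Generalized minors}

Let $G$ be a connected, simply connected, complex semisimple group, with
Lie algebra $\g$, opposite Borel subgroups $B,B^-$, and half-sum of
positive roots $\rho$. For a dominant weight $\lambda$, let $v_\lambda$
be a highest weight vector of the irreducible module $V(\lambda)$. Let
$v_\lambda^*\in V(\lambda)^*$ have weight $-\lambda$, with
$\pr{v_\lambda^*}{v_\lambda}=1$. The \emph{generalized principal minor}
is
\[
\Delta_\lambda(g)=\pr{v_\lambda^*}{g\,v_\lambda}.
\]
One has $\Delta_\lambda\Delta_\mu=\Delta_{\lambda+\mu}$. For dual bases
$v_a,v^a$ of $V(\mu)$ and $V(\mu)^*$, set
$\phi_a(g)=\pr{v_\mu^*}{gv_a}$ and $\psi_a(h)=\pr{v^a}{hv_\mu}$. Then
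\begin{equation}\label{CBG}
\Delta_\mu(gh)=\sum_a\phi_a(g)\,\psi_a(h),
\end{equation}
which is \eqref{CB} when $G=SL_N$ and $V(\mu)=\bigwedge^n\C^N$.

Fix nonzero dominant weights $\lambda_1,\dots,\lambda_r$, and write
\[
f_i=\Delta_{\lambda_i},\qquad \lambda(s)=\sum_i s_i\lambda_i,\qquad
\one=(1,\dots,1).
\]
Let $\Phi_L$ be the set of positive roots orthogonal to every
$\lambda_i$, and $\Phi$ the set of the other positive roots. They define
opposite parabolic subgroups $P=LU\supset B$ and $P^-=LU^-$, where the
Lie algebra $\uu$ of $U$ has roots $\Phi$. The enveloping algebra
$\cU(\g)$ acts on functions on $G$ by right translation. Weyl's
dimension polynomial for $L$ is
\[
d(\nu)=\prod_{\gamma\in\Phi_L}
\frac{\pr{\nu}{\gamma^\vee}}{\pr{\rho}{\gamma^\vee}} .
\]
For $\beta\in\Phi$ and an integer $n\ge1$, consider the non-constant
affine function
$\ell_{\beta,n}(s)=\pr{\lambda(s)+\rho}{\beta^\vee}-n$. For an
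irreducible hypersurface $H\subset\C^r$, define the integer
\begin{equation}\label{defe}
e(H)=\sum_{(\beta,n)\,:\ H=\{\ell_{\beta,n}=0\}} d(\rho-n\beta).
\end{equation}
The sum is finite, and its terms can have either sign. Finally, with
$\ell_H$ an equation of $H$, put
\begin{equation}\label{defb}
b_m(s)=\prod_H \ell_H(s)^{\,e(H+m)-e(H)} .
\end{equation}
Only hyperplanes contribute. Here and below, such polynomials are taken
up to a nonzero constant. The main result of the paper is the following.

\begin{prop}[Cayley identity for generalized minors]\label{main}
Let $m\in\N^r$ and $\mu=\lambda(m)$.
\begin{itemize}
\item[(a)] The exponents in \eqref{defb} are nonnegative, and only
finitely many are nonzero. There are unique $u_a(s)\in\cU(\uu^-)[s]$ such
that
\begin{equation}\label{allminors}
u_a(s)\,f^{s+m}=b_m(s)\,\phi_a\,f^s ,
\end{equation}
and consequently
\begin{equation}\label{maineq}
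\sum_a\psi_a(g^{-1})\,u_a(s)\,f^{s+m}=b_m(s)\,f^s .
\end{equation}
\item[(b)] The ideal $\mathcal{B}_m(f)$ is principal, and $b_m$ generates
it.
\end{itemize}
\end{prop}

The same ideal belongs to the polynomials obtained by restricting the
$f_i$ to an affine chart of $G/P$ (Lemma~\ref{chart}).

For example, take for the $\lambda_i$ all the fundamental weights. Then
$\Phi_L$ is empty and $d=1$, and we recover Kashiwara's formula
\[
b_m(s)=\prod_{\beta>0}\ \prod_{j=0}^{\pr{\mu}{\beta^\vee}-1}
\bigl(\pr{\lambda(s)+\rho}{\beta^\vee}+j\bigr).
\]

For $z\in\C^r$, let $M(z)$ be the $\g$-module induced from the character
$\lambda(z)$ of the Lie algebra of $P$. Every generalized Verma module
of scalar type has this form. We obtain the criterion conjectured by
Gyoja, together with a quantitative version.

\begin{coroll}\label{gyoja}
The module $M(z)$ is irreducible if and only if $b_\one(z-k\one)\neq0$
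for all integers $k\ge1$. If $r=1$, the number of nonzero proper terms
in the Jantzen filtration of $M(z)$ is
$\sum_{k\geq 1}\ord_{z-k}b_1$.
\end{coroll}

\subsection{Maximal parabolic subgroups}

Let $r=1$ and $\lambda=\lambda_1$. Write $\rho_L$ for the half-sum of
$\Phi_L$, and $\sigma_\beta$ for the reflection in $\beta$. Suppose that
\begin{equation}\label{kappa}
\rho-\rho_L=\kappa\lambda\qquad\text{for some }\kappa>0 .
\end{equation}
This holds whenever $P$ is maximal. For rational $\alpha$, put
\[
\delta(\alpha)=\#\{\beta\in\Phi:
\pr{\rho-\alpha\lambda}{\beta^\vee}=0\},\qquad
A(\alpha)=\sum_{\beta\in\Phi\,:\ \alpha\pr{\lambda}{\beta^\vee}\in\Z}
d(\sigma_\beta\rho_L).
\]
Thus $\delta(\alpha)$ is the multiplicity of $-\alpha$ as a zero of the
polynomial $\dim V(s\lambda)$.

\begin{prop}\label{maxpar}
Under \eqref{kappa}, the multiplicity of $-\alpha$ as a root of the
$b$-function of $\Delta_\lambda$ is
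\[
\begin{cases}
\delta(\alpha)-\delta(\alpha-1) & \text{if }\alpha\le\kappa,\\
A(\alpha)-\delta(\alpha-1) & \text{if }\kappa<\alpha<\kappa+1,\\
0 & \text{if }\alpha\ge\kappa+1 .
\end{cases}
\]
The degree of the $b$-function is
$\sum_{\beta\in\Phi}\pr{\lambda}{\beta^\vee}\,d(\sigma_\beta\rho_L)$.
\end{prop}

For $G=SL_{2n}$ and $V(\lambda)=\bigwedge^n\C^{2n}$, we have $\kappa=n$
and $\delta(\alpha)=\alpha$ for $\alpha=0,\dots,n$. This gives the
polynomial in \eqref{cayley}. The orthogonal Grassmannians give the
following family, in which the middle case of Proposition~\ref{maxpar}
contributes.

\begin{coroll}\label{orth}
Let $Z$ be a generic antisymmetric $k\times k$ matrix and $X$ a generic
$k\times 2p$ matrix, with $k,p\ge1$. The $b$-function of
$\det(Z+XX^{\rm T})$ is
\[
\prod_{j=1}^{\min(k,\,2p-1)}(s+j)\ \prod_{j=0}^{k-1+\epsilon}
\Bigl(s+p+\frac j2\Bigr),
\]
where $\epsilon=1$ if $k$ is even and $k\ge2p$, and $\epsilon=0$
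otherwise.
\end{coroll}

\subsection{Constant coefficients}

The operator in \eqref{cayley} has constant coefficients. In
\cite{CSS2} it is conjectured that this alone forces minimality. That
was known for relative invariants of reductive prehomogeneous vector
spaces. It holds for every polynomial.

\begin{prop}\label{const}
Let $F\in\C[x_1,\dots,x_N]$ be nonzero. Suppose that
$Q(\partial)F^{s+1}=b(s)F^s$, where $b\ne0$ and $Q$ is a polynomial in
the derivatives alone. Then $b$ is a constant multiple of the
$b$-function of $F$.
\end{prop}

Proposition~\ref{main} rests on two classical theorems, both stated
where they are used: Jantzen's determinant formula and the
Beilinson--Bernstein theorem. The idea of building the operator from a
Verma module and a finite-dimensional module, and of studying $b_m$ as a
cocycle in $m$, is Kashiwara's \cite{Kas}. The step that handles
arbitrary $P$ is Lemma~\ref{cocycle}. It shows that the smallest
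denominators in the noncommutative Cauchy--Binet sum multiply exactly.

Section~\ref{s2} realizes Verma modules as spaces of functions.
Section~\ref{s3} identifies $e(H)$ with the length of a Jantzen
filtration. In Section~\ref{s4} we construct the operators and prove
Lemma~\ref{cocycle}. Section~\ref{s5} converts equations with arbitrary
differential operators into equations in $\cU(\g)$. We prove
Proposition~\ref{main} and Corollary~\ref{gyoja} in Section~\ref{s6},
and Proposition~\ref{maxpar} and Corollary~\ref{orth} in
Section~\ref{s7}. Section~\ref{s8}, which is independent of the rest,
contains the proof of Proposition~\ref{const}.

\section{Verma modules as spaces of functions}\label{s2}

Put $R=\C[s]$, and let $\cO(G)$ be the ring of regular functions on $G$.
Left-invariant vector fields trivialize the tangent bundle, so
$\cD=\cO(G)\,\cU(\g)$. Each $\lambda_i$ is a character of $P$ and of
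$P^-$, and
\[
f_i(p^-gp)=\lambda_i(p^-)\,f_i(g)\,\lambda_i(p)
\qquad(p^-\in P^-,\ p\in P).
\]
The set $\Omega=\{f_1\cdots f_r\ne0\}$ is the big cell
$P^-U\cong P^-\times U$.

\begin{lemma}\label{chart}
Let $w_0\in G$ represent the longest element of the Weyl group. Define
polynomials $F_i(u)=f_i(w_0u)$ on the affine space $U^-$. Then
$\mathcal{B}_m(f)=\mathcal{B}_m(F)$.
\end{lemma}

\begin{proof}
Membership of $b(s)f^s$ in $\cD[s]f^{s+m}$ is a local condition on the
affine variety $G$. On the open set $w_0U^-P\cong U^-\times P$, the
function $f_i$ is $F_i$ times a unit, so there the condition reads
$b\in\mathcal{B}_m(F)$. Left translation by an element of $B^-$
multiplies each $f_i$ by a constant. The translates of the open set
cover $G$, because $w_0P$ is the only closed $B^-$-orbit in $G/P$.
\end{proof}

Let $M(s)$ be the module induced from $\lambda(s)$ over the ring $R$. It
is free of rank one over $\cU(\uu^-)\otimes R$. Put
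\[
N(s)=\bigl(\cO(P^-\backslash\Omega)\otimes R\bigr)f^s .
\]
This is a $\g$-module, since $(xf_i)/f_i$ is left $P^-$-invariant for
$x\in\g$. The Lie algebra of $P$ acts on $f^s$ by $\lambda(s)$. We
therefore have a homomorphism
\[
\iota:M(s)\longrightarrow N(s),\qquad u\longmapsto uf^s .
\]
Both modules are direct sums of weight spaces, with weights
$\lambda(s)-\eta$. These spaces are free of finite rank over $R$, and we
write $\iota_\eta$ for the component of $\iota$.

Restriction to $U$ identifies $N(s)$ with $\cO(U)\otimes R$. Hence
$(y,\varphi)\mapsto(y\varphi)(1)$, for $y\in\cU(\uu)$, is a perfect
pairing on each weight space. Since $f^s=1$ on $U^-$, the value
$(y\,uf^s)(1)$ is the coefficient of the highest weight vector in
$yu\in M(s)$. Thus $\iota_\eta$ is the matrix of the contravariant
(Shapovalov) form. In particular, for $z\in\C^r$, the module $M(z)$ is
irreducible exactly when no $\det\iota_\eta$ vanishes at $z$.

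For $m\in\N^r$ and $\mu=\lambda(m)$, let $\cV_m$ be the span of the
functions $\phi_a$ in \eqref{CBG}. By the Borel--Weil theorem, $\cV_m$
consists of all $\varphi\in\cO(G)$ with
$\varphi(p^-g)=\mu(p^-)\varphi(g)$. So $\cV_mf^s\subset N(s+m)$. Every
regular function on $\Omega$ becomes regular on $G$ after multiplication
by a power of $f_1\cdots f_r$. It follows that
\begin{equation}\label{exhaust}
N(s+m)=\bigcup_{k\ge0}\,R\,\cV_{m+k\one}\,f^{s-k\one},
\end{equation}
and the union is increasing.

\section{A lemma on the Jantzen filtration}\label{s3}

Let $W_L$ be the Weyl group of $L$, and for an integral weight $\nu$ put
\[
\chi_L(\nu)=
\frac{\sum_{w\in W_L}\operatorname{sgn}(w)\,e^{w(\nu+\rho_L)}}
{\sum_{w\in W_L}\operatorname{sgn}(w)\,e^{w\rho_L}} .
\]
This is zero or, up to sign, an irreducible character of $L$. Its
coefficients add up to $d(\nu+\rho)$. Jantzen's determinant formula
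\cite{Jan} (see also \cite[Chapter 9]{Hum}) states that, up to a nonzero
constant,
\begin{equation}\label{jantzen}
\det\iota_\eta=\prod_{\beta\in\Phi}\ \prod_{n\ge1}
\ell_{\beta,n}(s)^{\,\chi_{\beta,n}(\eta)} ,
\end{equation}
where $\chi_{\beta,n}(\eta)$ is the coefficient of $e^{-\eta}$ in
$\chi_L(-n\beta)\cdot\operatorname{ch}\cU(\uu^-)$. In particular $\iota$
is injective, and it becomes bijective over the field $\C(s)$.

Fix an irreducible hypersurface $H$. Let $R_H$ be the local ring of $R$
along $H$. It is a discrete valuation ring, with uniformizer
$\pi=\ell_H$ and residue field $K$. A subscript $H$ will denote
extension of scalars to $R_H$. The \emph{Jantzen filtration} of
$\overline M=M(s)_H/\pi M(s)_H$ consists of the submodules
\[
\overline M^{\,i}=\text{image in $\overline M$ of }
\{v\in M(s)_H:\iota v\in\pi^iN(s)_H\},\qquad i\ge0 .
\]
The next proof compares rates of growth, a familiar device in the theory
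of Gelfand--Kirillov dimension.

\begin{lemma}\label{length}
The integer $e(H)$ is the largest $i$ with $\overline M^{\,i}\ne0$. It is
also the least $i\geq 0$ with $\pi^iN(s)_H\subset\iota M(s)_H$.
\end{lemma}

\begin{proof}
Put each $\iota_\eta$ in Smith normal form over $R_H$. This shows that
the two numbers in the statement are equal (a priori they may be
infinite), and that
\begin{equation}\label{sumformula}
\sum_{i\ge1}\dim_K\overline M^{\,i}_\eta=\ord_H\det\iota_\eta .
\end{equation}

Let $|\eta|$ be the sum of the coefficients in $\eta$ of the simple roots
belonging to $\Phi$. Let $\Pi(k)$ be the dimension of the part of
$\overline M$ with $|\eta|\le k$. By the Poincar\'e--Birkhoff--Witt
theorem, $\Pi(k)$ is asymptotic to a positive multiple of $k^{|\Phi|}$.
Hence $\Pi(k-c)/\Pi(k)\to1$ for each fixed $c$.

Every weight $-\eta$ of $\chi_L(-n\beta)$ has $|\eta|=n|\beta|$. Summing
\eqref{sumformula} over $|\eta|\le k$ and using \eqref{jantzen}, we get
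\[
\sum_{i\ge1}\dim_K\overline M^{\,i}_{\le k}
=\sum_{(\beta,n)\,:\ H=\{\ell_{\beta,n}=0\}}
d(\rho-n\beta)\,\Pi(k-n|\beta|).
\]
After division by $\Pi(k)$, the right side tends to $e(H)$.

Now suppose that $\overline M^{\,i}\ne0$, and choose a nonzero weight
vector $v\in\overline M^{\,i}_\eta$. The module $\overline M$ is free of
rank one over the domain $\cU(\uu^-)\otimes K$, so $v$ generates a free
submodule. Therefore
\[
\Pi(k-|\eta|)\le\dim_K\overline M^{\,i}_{\le k}\le\Pi(k).
\]
Each nonzero term $\overline M^{\,i}$ with $i\ge1$ thus contributes
exactly $1$ to the limit. Since the limit is finite, there are finitely
many such terms, and their number is $e(H)$.
\end{proof}

\section{The noncommutative Cauchy--Binet sum}\label{s4}

Fix $m\in\N^r$. Over $\C(s)$, each $\phi_af^s\in N(s+m)$ has a unique
preimage under $\iota$. Write these preimages in a basis of
$\cU(\uu^-)$, and let $c_m(s)$ be the least common denominator of all
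their coordinates. Then
\begin{equation}\label{defc}
c\,\cV_mf^s\subset\iota M(s+m)\iff c_m\text{ divides }c .
\end{equation}
This holds for $c\in R$, and equally after localization to any $R_H$.
There are unique $u_a(s)\in\cU(\uu^-)[s]$ with
\begin{equation}\label{defu}
u_a(s)\,f^{s+m}=c_m(s)\,\phi_a\,f^s .
\end{equation}

The coordinates of the $u_a(s)$, taken all together, have no common
factor. Indeed, by the choice of $c_m$, no prime factor of $c_m$ divides
all of them. On the other hand, $f^m\in\cV_m$ and $\iota(1)=f^{s+m}$, so
$c_m$ is itself a linear combination of these coordinates.

Putting $h=g^{-1}$ in \eqref{CBG} gives
$\sum_a\psi_a(g^{-1})\phi_a(g)=1$. Thus \eqref{defu} implies
\begin{equation}\label{cmineq}
\sum_a\psi_a(g^{-1})\,u_a(s)\,f^{s+m}=c_m(s)\,f^s,
\qquad\text{so that}\quad c_m\in\mathcal{B}_m(f).
\end{equation}

\begin{lemma}\label{cocycle}
For all $m,m'\in\N^r$ we have $c_{m+m'}(s)=c_m(s)\,c_{m'}(s+m)$, up to a
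nonzero constant.
\end{lemma}

\begin{proof}
Take a second copy of $G$, with variable $h$. Let $x\in\uu^-$ act on its
functions by
$(x\psi)(h)=\frac{d}{d\tau}\psi(e^{-\tau x}h)|_{\tau=0}$. Let $\cS$ be the
algebra generated by these vector fields and by $\cO(G)$. As a vector
space, $\cS=\cO(G)\otimes\cU(\uu^-)$. It is a subalgebra of the ring of
differential operators on $G$, so it is a domain, and it remains a
domain after any extension of the ground field. Define
\[
\omega_m(s)=\sum_a\psi_a\,u_a(s)\ \in\ \cS\otimes R .
\]
The $\psi_a$ are linearly independent. Hence $\omega_m$ is
\emph{primitive}, meaning that no prime element of $R$ divides it. The
algebra $\cS\otimes R/(\pi)$ is a domain for every prime $\pi$, so a
product of primitive elements is primitive.

Let $\cS$ act on $\cO(G)\otimes\cO(\Omega)[s]f^s$ as follows: functions
multiply the first factor, and $x\in\uu^-$ acts by
$x\otimes1+1\otimes x$. Put
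\[
E_m=\sum_a\psi_a\otimes\phi_a .
\]
By \eqref{CBG}, $E_m$ is the function $\Delta_{\lambda(m)}(gh)$. Hence
$E_mE_{m'}=E_{m+m'}$. Also, $E_m$ is unchanged under
$(g,h)\mapsto(ge^{\tau x},e^{-\tau x}h)$, so multiplication by $E_m$
commutes with $\cS$. In this notation \eqref{defu} reads
\[
\omega_m(s)\,(1\otimes f^{s+m})=c_m(s)\,E_m\,(1\otimes f^s).
\]
Applying this formula twice, we find
\[
\omega_m(s)\,\omega_{m'}(s+m)\,(1\otimes f^{s+m+m'})
=c_m(s)\,c_{m'}(s+m)\,E_{m+m'}\,(1\otimes f^s).
\]
Since $\iota$ is injective, no nonzero element of $\cS\otimes R$
annihilates $1\otimes f^{s+m+m'}$. Comparison with the formula for
$m+m'$ therefore gives
\[
c_{m+m'}(s)\;\omega_m(s)\,\omega_{m'}(s+m)
=c_m(s)\,c_{m'}(s+m)\;\omega_{m+m'}(s).
\]
Both $\omega_m(s)\omega_{m'}(s+m)$ and $\omega_{m+m'}(s)$ are primitive.
So the two scalar factors agree up to a constant.
\end{proof}

\section{From differential operators to the enveloping algebra}\label{s5}

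We use the following part of the Beilinson--Bernstein theorem
\cite{BB}; see also \cite[Chapter 11]{HTT}. Let $Y=B^-\backslash G$.
For a weight $\nu$, let $\cD_\nu$ be the sheaf of twisted differential
operators on $Y$ acting on functions with
$\varphi(bg)=\nu(b)\varphi(g)$ for $b\in B^-$. With this normalization,
a dominant integral $\nu$ gives the line bundle whose sections form
$V(\nu)$. Then:
\begin{itemize}
\item[(i)] the map $\cU(\g)\to\Gamma(Y,\cD_\nu)$ is surjective;
\item[(ii)] if $\pr{\nu+\rho}{\beta^\vee}\notin\Z_{\le0}$ for every
positive root $\beta$, the functor $\Gamma(Y,-)$ is exact on
quasi-coherent $\cD_\nu$-modules.
\end{itemize}
The theorem holds over algebraically closed fields of characteristic
zero, and hence over $K$ by extension of scalars.

\begin{lemma}\label{global}
Fix $H$ and $m\in\N^r$. For all large $k$, with $s'=s+m+k\one$,
\[
N(s')_H\cap(\cD\otimes R_H)f^{s'}=\iota M(s')_H .
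\]
\end{lemma}

\begin{proof}
Let $\nu$ be $\lambda(s')$ reduced modulo $\pi$. For $\beta\in\Phi_L$,
the number $\pr{\nu+\rho}{\beta^\vee}$ is a positive integer. For
$\beta\in\Phi$, it is a fixed element of $K$ plus $k$ times a positive
integer. So the hypothesis of (ii) holds for large $k$.

Let $\mathcal{N}$ be the sheaf on $Y$ whose sections over $Y_0$ are the
expressions $\theta f^{s'}$, with
$\theta\in\cO(Y_0\cap(B^-\backslash\Omega))\otimes R_H$. Since
$B^-\backslash P^-$ is projective and connected,
$\Gamma(Y,\mathcal{N})=N(s')_H$. Let $\cL\subset\mathcal{N}$ be the
subsheaf generated by $f^{s'}$ under $\cO_Y$, $R_H$ and $\g$.

Suppose that $\varphi\in N(s')_H$ can be written as
$\sum_j\theta_j\,y_jf^{s'}$, with $\theta_j\in\cO(G)$ and
$y_j\in\cU(\g)\otimes R_H$. The functions $\varphi/f^{s'}$ and
$(y_jf^{s'})/f^{s'}$ are left $B^-$-invariant. Pulling the identity back
along local sections of $G\to Y$ shows that $\varphi\in\Gamma(Y,\cL)$.
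It remains to prove that $\Gamma(Y,\cL)=\iota M(s')_H$.

The sheaf $\cL/\pi\cL$ is a $\cD_\nu$-module generated by the class of
$f^{s'}$, so it is a quotient of $\cD_\nu$. By (i) and (ii), each of its
global sections is the class of an element of $\iota M(s')_H$. As $\cL$
has no $\pi$-torsion, this gives
\[
\Gamma(Y,\cL)=\iota M(s')_H+\pi\,\Gamma(Y,\cL).
\]
Now $\Gamma(Y,\cL)$ is a $\g$-submodule of $N(s')_H$. It is therefore the
sum of its weight spaces, and each of them is finitely generated over
$R_H$. Nakayama's lemma, applied to each weight space, completes the
proof.
\end{proof}

\section{The Cayley identity for generalized minors}\label{s6}

\begin{proof}[Proof of Proposition~\ref{main}]
(a) Fix $H$. By \eqref{defc}, the order of $c_{m+k\one}(s-k\one)$ along
$H$ is the least $i$ such that
\[
\pi^i\,\cV_{m+k\one}\,f^{s-k\one}\subset\iota M(s+m)_H .
\]
By \eqref{exhaust}, the spaces on the left increase with $k$ and span
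$\pi^iN(s+m)$. Lemma~\ref{length}, with $s$ replaced by $s+m$, therefore
gives
\[
\ord_H c_{m+k\one}(s-k\one)=e(H+m)\qquad\text{for all large }k .
\]
The case $m=0$ gives $\ord_Hc_{k\one}(s-k\one)=e(H)$ for large $k$. By
Lemma~\ref{cocycle},
\[
c_{m+k\one}(s-k\one)=c_{k\one}(s-k\one)\,c_m(s).
\]
Hence $\ord_Hc_m=e(H+m)-e(H)$ for every $H$. Since $c_m$ is a nonzero
polynomial, these integers are nonnegative and almost all zero, and
$c_m=b_m$. Equations \eqref{allminors} and \eqref{maineq} are now
\eqref{defu} and \eqref{cmineq}.

(b) By (a), $b_m\in\mathcal{B}_m(f)$. Conversely, let
$b\in\mathcal{B}_m(f)$. Fix $H$, and take $k$ and $s'=s+m+k\one$ as in
Lemma~\ref{global}. Combining the equation for $b$ with \eqref{cmineq}
for the shift $k\one$, we get
\[
b(s)\,c_{k\one}(s+m)\,f^s\in\cD[s]\,f^{s'} .
\]
Multiply by any $\phi\in\cV_{m+k\one}$. The result still lies in
$\cD[s]f^{s'}$, and it also lies in $N(s')$. By Lemma~\ref{global},
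\[
b(s)\,c_{k\one}(s+m)\,\cV_{m+k\one}\,f^s\subset\iota M(s')_H .
\]
By \eqref{defc}, the polynomial $c_{m+k\one}(s)$ divides
$b(s)\,c_{k\one}(s+m)$ in $R_H$. By Lemma~\ref{cocycle},
$c_{m+k\one}(s)=c_m(s)\,c_{k\one}(s+m)$. So $\ord_Hb\ge\ord_Hc_m$. This
holds for every $H$, and therefore $b_m=c_m$ divides $b$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{gyoja}]
For fixed $H$ and large $k$, the translate $H-k\one$ is none of the
hyperplanes $\{\ell_{\beta,n}=0\}$, since
$\pr{\lambda(\one)}{\beta^\vee}>0$ for $\beta\in\Phi$. Then
$e(H-k\one)=0$, and \eqref{defb} telescopes to
\[
\sum_{k\ge1}\ord_H b_\one(s-k\one)=e(H).
\]
By Lemma~\ref{length} and \eqref{sumformula}, $e(H)>0$ exactly when some
$\det\iota_\eta$ vanishes on $H$. So the polynomials $\det\iota_\eta$ and
the polynomials $b_\one(s-k\one)$, $k\ge1$, have the same union of zero
sets. This proves the criterion. For $r=1$, the hypersurface $H$ is a
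point $z$, and the last assertion is Lemma~\ref{length}.
\end{proof}

\section{Maximal parabolic subgroups and an example}\label{s7}

\begin{proof}[Proof of Proposition~\ref{maxpar}]
Put $t=s+\kappa$ and $\nu_t=s\lambda+\rho=t\lambda+\rho_L$, and write
$J(t)=e(\{s\})$. Since $\lambda$ is orthogonal to $\Phi_L$, formula
\eqref{defe} becomes
\begin{equation}\label{Jt}
J(t)=\sum_{\beta\in\Phi\,:\ \pr{\nu_t}{\beta^\vee}\in\Z_{>0}}
d(\sigma_\beta\nu_t).
\end{equation}
By Proposition~\ref{main}, the multiplicity of the root $s$ is
$J(t+1)-J(t)$. It vanishes unless $s$ is rational. We establish three
facts about $J$.

First, $J(t)=0$ for $t\le0$. Indeed, if $J(t)>0$, then $M(s)$ is
reducible at this value of $s$. It then has a highest weight vector of
weight $s\lambda-\eta$, where $\eta$ is a nonempty sum of roots in
$\Phi$ and $-\eta$ is dominant for $L$. The Casimir operator gives
\[
0=(\nu_t-\eta,\nu_t-\eta)-(\nu_t,\nu_t)
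=(\eta,\eta)-2(\rho_L,\eta)-2t\,(\lambda,\eta).
\]
Here $(\rho_L,\eta)\le0$ and $(\lambda,\eta)>0$, so $t>0$.

Second, fix the class of $s=-\alpha$ modulo $\Z$. The set $\Phi_\alpha$
of $\beta\in\Phi$ with $\pr{\nu_t}{\beta^\vee}\in\Z$ is the set over which
$A(\alpha)$ is summed. The expression
$\sum_{\beta\in\Phi_\alpha}d(\sigma_\beta\nu_t)$ is a polynomial in $t$,
and it equals $J(t)$ for large $t$ in the class. The $b$-function has
finitely many roots, so $J(t+1)=J(t)$ for large $t$. The polynomial is
therefore constant, and its value at $t=0$ is $A(\alpha)$.

Third, let $w$ be the longest element of $W_L$. It permutes $\Phi$, and
we have $\nu_{-t}=-w\nu_t$ and $d(-w\nu)=d(\nu)$. Hence
\[
\pr{\nu_{-t}}{(w\beta)^\vee}=-\pr{\nu_t}{\beta^\vee},\qquad
d(\sigma_{w\beta}\nu_{-t})=d(\sigma_\beta\nu_t).
\]
So the terms of the constant sum with $\pr{\nu_t}{\beta^\vee}<0$ add up
to $J(-t)$. Each term with $\pr{\nu_t}{\beta^\vee}=0$ equals
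$d(\nu_t)=1$. This gives
\[
J(t)+J(-t)+\delta(\alpha)=A(\alpha),\qquad t=\kappa-\alpha .
\]

It follows that $J(\kappa-\alpha)=A(\alpha)-\delta(\alpha)$ for
$\alpha\le\kappa$, and $J(\kappa-\alpha)=0$ for $\alpha\ge\kappa$. Since
$A(\alpha-1)=A(\alpha)$, taking differences gives the three cases.

The multiplicities in the class of $\alpha$ add up to $A(\alpha)$. A root
$\beta$ belongs to $\Phi_\alpha$ for exactly $\pr{\lambda}{\beta^\vee}$
classes, and the formula for the degree follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{orth}]
Take $G=\mathrm{Spin}_{2k+2p}$ and
$\lambda=\varepsilon_1+\dots+\varepsilon_k$. Then $G/P$ is the variety of
isotropic $k$-planes. In the chart of Lemma~\ref{chart}, such a plane is
the row space of $(I,\ X,\ Z-\frac12XX^{\rm T})$, and $\Delta_\lambda$ is
the determinant of the last block, up to a constant. Rescaling $X$ gives
our polynomial.

Condition \eqref{kappa} holds with $\kappa=p+(k-1)/2$. The ratios
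$\pr{\rho}{\beta^\vee}/\pr{\lambda}{\beta^\vee}$, for $\beta\in\Phi$, are
\begin{itemize}
\item $i+c$, for $1\le i\le k$ and $0\le c\le2p-2$, with $c=p-1$ taken
twice;
\item $p-1+(i+j)/2$, for $1\le i<j\le k$.
\end{itemize}
For $\alpha\le\kappa$, the first list contributes $1$ to
$\delta(\alpha)-\delta(\alpha-1)$ at each of
$\alpha=1,\dots,\min(k,2p-1)$, and a further $1$ at $\alpha=p$. The
second list contributes $1$ at $\alpha=p+j/2$, for $1\le j\le k-1$.

All roots lie in $\frac12\Z$, so the only remaining candidate is
$\alpha=\kappa+\frac12=p+k/2$. Its multiplicity is $J(\frac12)$, which we
compute from \eqref{Jt}. We have
\[
\nu_{1/2}=\Bigl(\frac k2,\ \frac k2-1,\ \dots,\ 1-\frac k2\ ;\
p-1,\ \dots,\ 1,\ 0\Bigr).
\]
The polynomial $d$ vanishes when two entries of the first block
coincide, or when two entries of the second block agree up to sign.

A reflection in $\varepsilon_i+\varepsilon_j$, with $i<j\le k$, replaces
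two entries $x>y$ of the first block by $-y,-x$. If $x+y>0$, repetition
is avoided only for $x=k/2$ and $y=0$. This requires $k$ to be even, and
the term is then $+1$.

The other roots of $\Phi$ are integral only for even $k$. Their
reflections replace an entry $x$ of the first block by some $y<x$, where
$|y|$ is an entry of the second block; that entry becomes $\pm x$. The
first block forces $y\le-k/2$. The second block then forces $x=k/2$ and
$y=-k/2$. This term exists exactly when $k\le2p-2$, and it equals
$(-1)^{k-1}=-1$. Thus $J(\frac12)=\epsilon$.
\end{proof}

\section{Direct proof of minimality for constant coefficients}\label{s8}

\begin{proof}[Proof of Proposition~\ref{const}]
Let $b_F$ be the $b$-function of $F$, so that $b=c\,b_F$ for some
polynomial $c$. Suppose that $c$ has a root $z$. Let $\cD$ now denote the
Weyl algebra, and put $\Lambda=\cD[s]F^{s+1}$. Since
$b_F(s)F^s\in\Lambda$, we have
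\[
Q\,F^{s+1}=c(s)\,b_F(s)F^s\in(s-z)\Lambda .
\]
So $Q$ annihilates the generator of $\Lambda/(s-z)\Lambda$.

Because $Q$ has constant coefficients, the commutator with $Q$ lowers the
degree in $x$, and so it is locally nilpotent on $\cD[s]$. In any
$\cD[s]$-module, the elements annihilated by some power of $Q$ therefore
form a submodule. It follows that $Q$ is locally nilpotent on
$\Lambda/(s-z)\Lambda$, and hence on $\Lambda/(s-z)^j\Lambda$ for every
$j$.

Take $j=\deg b+1$. For some $n$ we then have
\[
Q^nF^{s+1}\in(s-z)^j\Lambda\subset(s-z)^j\,\C[x,F^{-1},s]\,F^s .
\]
On the other hand,
\[
Q^nF^{s+1}=b(s)\,b(s-1)\cdots b(s-n+1)\,F^{s+1-n}.
\]
The product on the right vanishes at $s=z$ to order
$\sum_{i<n}\ord_{z-i}b$, which is at most $\deg b$. This contradiction
shows that $c$ is constant.
\end{proof}

\end{document}
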